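# The Bergman kernel at finite type and real-analytic boundary points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Lee determined the nontangential growth of the Bergman kernel on the model domains $\operatorname{Im}w>|f(z)|^2$. We determine it on every bounded pseudoconvex domain, in every dimension, at every boundary point that is smooth of finite type or real-analytic. The kernel is comparable to $\delta^{-2c}|\log\delta|^{1-l}$, where $c$ is the least complex singularity exponent of a holomorphic map dominating the defining function. We compute $c$ from jets of holomorphic curves and prove that it is lower semicontinuous. At finite type points we also determine the growth of the Bergman metric in all directions.

## 1. Introduction

Let $\Omega\subset\mathbb C^d$, $d=n+1\ge2$, be a bounded pseudoconvex domain. Write $K_\Omega$ for its Bergman kernel on the diagonal, $B_\Omega$ for its Bergman metric, and $\delta$ for the boundary distance. A *cone* at $p\in\partial\Omega$ is a set $\{\zeta\in\Omega:|\zeta-p|\le A\delta(\zeta)\}$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to positive constants.

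### Previous results

Beyond the strongly pseudoconvex case, the exact growth of $K_\Omega$ is known under additional structural hypotheses.

* Uniform estimates hold for finite type domains in $\mathbb C^2$ (Catlin [Ca], with expansions by Hsiao–Savale [HS]). They also hold for finite type domains that are convex (McNeal [Mc]), have Levi corank one (Cho [Cho]), or admit suitable extremal bases (Charpentier–Dupain [CD]).
* At h-extendible points the nontangential growth is a power of $\delta$ determined by the multitype (Boas–Straube–Yu [BSY]; see also [DH2]).
* Herbort [He] discovered that logarithmic factors occur. Kamimoto [K1, K2] obtained asymptotics for torus-invariant models in terms of the Newton polyhedron. Chiang [Ch] recently treated semipositive line bundles under structural or spectral hypotheses on the local model.
* For $\operatorname{Im}w>|f(z)|^2$, with $f$ a holomorphic map and $f(0)=0$, Chen and Lee [CL, Theorem 1] proved $K\asymp\delta^{-2-c_0(f)}|\log\delta|^{1-l}$ in cones at $0$.

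At a general finite type point there are estimates that need not be sharp [DHO, DH1]. To my knowledge, neither the exact order of growth nor the rationality of the growth exponent was known there, even in $\mathbb C^3$.

### New results

Let $r$ be a local defining function at $p$. Call $p$ **admissible** if either

* **(A)** $r$ is real-analytic near $p$, with no condition on the type, or
* **(B)** $r$ is $C^\infty$ near $p$, and $p$ has finite D'Angelo type.

A **majorant** at $p$ is a holomorphic germ $F:(\mathbb C^d,p)\to(\mathbb C^k,0)$, for any $k$, such that $|r|\lesssim|F|$ in a full neighbourhood of $p$. For a small neighbourhood $U_0$ of $p$, resolution of singularities gives
$$v_F(t):=\operatorname{Vol}\bigl(U_0\cap\{|F|<t\}\bigr)\asymp t^{2c_p(F)}|\log t|^{l_p(F)-1}\qquad(t\to0).$$
Here $c_p(F)=\sup\{c:|F|^{-c}\in L^2\text{ near }p\}\in\mathbb Q$ is the complex singularity exponent, and $l_p(F)$ is a positive integer.

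**Theorem 1.** *At every admissible point $p$ there is a majorant $F$ such that $v_G\lesssim v_F$ for every majorant $G$. As $\zeta\to p$ in any cone,*
$$K_\Omega(\zeta)\asymp\frac1{v_F(\delta(\zeta))}\asymp\delta(\zeta)^{-2c(p)}\,|\log\delta(\zeta)|^{1-l}.$$
*Here $c(p)=\min_Gc_p(G)\in\mathbb Q$, the minimum being over all majorants, and $l=l_p(F)\in\{1,\dots,d-1\}$.*

For $k\geq 2$ put
$$C_k(p)=\Big\{(v_1,\dots,v_{k-1})\in(\mathbb C^d)^{k-1}:\ r\Big(p+\sum_j v_j\tau^j\Big)=O(|\tau|^k)\Big\},$$
where $\tau$ is a complex variable.

**Theorem 2.** *Let $p$ be admissible.*

1. *Each $C_k(p)$ is complex algebraic, and $c(p)=d-\sup_k\frac1k\dim_{\mathbb C}C_k(p)$.*
2. *We have $c(p')\ge c(p)$ for all boundary points $p'$ near $p$.*
3. *For fixed $d$, the set of all values $c(p)$, over all domains and admissible points, contains no infinite strictly increasing sequence. In particular it is nowhere dense.*

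Chen and Lee asked, for $C^2$ domains, whether the growth exponents are dense in $[2,d+1]$ and whether they are lower semicontinuous [CL, Questions 1 and 2]. For admissible points the answers are therefore no and yes, respectively.

**Theorem 3.** *In case (B) there are independent linear forms $\ell_1,\dots,\ell_d$, rational numbers $a_j$ and integers $e_j$ such that, as $\zeta\to p$ in any cone and uniformly in $Y\in\mathbb C^d$,*
$$B_\Omega(\zeta;Y)^2\asymp\sum_{j=1}^d|\ell_j(Y)|^2\,\delta(\zeta)^{-a_j}|\log\delta(\zeta)|^{e_j}.$$

The constants depend on $p$ and on the cone. We do not obtain the leading coefficients or the uniformity in $p$ that are available in some of the special cases above.

**Examples.** Suppose a majorant $F$ vanishes to the same order as $r$ on every holomorphic curve through $p$. The curve criterion for integral dependence gives $|F|\lesssim|G|$ for every majorant $G$, so Theorem 1 holds with this $F$.

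For $r=|f|^2-\operatorname{Im}w$ we may take $F=(w,(f_if_j)_{i,j})$. This recovers the theorem of Chen and Lee, including its infinite type cases.

Next let $P(\tau)=|\tau|^8+\frac{15}7|\tau|^2\operatorname{Re}\tau^6$ be the Kohn–Nirenberg polynomial, which is subharmonic and changes sign. For
$$r=\operatorname{Re}w+P(z_1z_2)+|z_1|^{18}+|z_2|^{18},$$
averaging over circles shows that we may take $F=(w,z_1^8z_2^8,z_1^{18},z_2^{18})$. Thus $K\asymp\delta^{-9/4}|\log\delta|^{-1}$.

All three theorems come from the following structure theorem.

**Theorem 4.** *At an admissible point there are finitely many majorants $F_1,\dots,F_s$ and a neighbourhood $U$ of $p$ with these properties.*

*(a) For every holomorphic germ $\gamma:(\mathbb C,0)\to(\mathbb C^d,p)$, we have $\operatorname{ord}(r\circ\gamma)=\max_j\operatorname{ord}(F_j\circ\gamma)$.*

*(b) There is a continuous function $M\asymp\min_j|F_j|$ on $U$ such that $\log M$ is plurisubharmonic (psh).*

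*(c) There are $\eta>0$ and a continuous psh function $\Psi<0$ on $\Omega\cap U$ with $-\Psi\asymp M^{-\eta}$.*

Sections 2–5 prove Theorem 4. The first step is to monomialize a real function by *holomorphic* blow-ups, following Zariski's scheme of local uniformization and compactness. Pseudoconvexity makes the required condition open. We then build $M$ and $\Psi$ from Fourier components in the normal directions to the resulting divisor. Sections 6–8 deduce Theorems 1–3.

## 2. Normal form

For a $(1,0)$-vector $\xi$ and a possibly complex-valued function $f$, write
$$\xi f=\sum\xi_jf_{z_j},\qquad\bar\xi f=\sum\bar\xi_jf_{\bar z_j},\qquad\mathcal Lf=\sum f_{z_j\bar z_k}\xi_j\bar\xi_k.$$
A monomial $z^\alpha\bar z^\beta$ is *pure* if $\alpha=0$ or $\beta=0$.

Choose holomorphic coordinates $(z,w)\in\mathbb C^n\times\mathbb C$ centred at $p$ and a defining function
$$r=\operatorname{Re}w+\phi(z,v),\qquad v=\operatorname{Im}w,\quad\phi(0)=0,\quad d\phi(0)=0.$$
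Put $\rho_*(z)=\phi(z,0)$ and $\sigma(z)=\phi_v(z,0)$. Then
$$r=\operatorname{Re}w+\rho_*(z)+o(1)|w|\qquad\text{as }(z,w)\to0.\tag{1}$$

In case (A), use normal coordinates [BER, §4.2], so that $\rho_*$ and $\sigma$ have no pure terms. Set $\rho=\rho_*$.

In case (B), let $T$ be an integer at least equal to the type, and use normal coordinates for the degree $T$ Taylor polynomial of $r$. Let $\rho$ be the degree $T$ Taylor polynomial of $\rho_*$.

In both cases $\rho$ is real-analytic and has no pure terms.

Each $\xi\in\mathbb C^n$ extends to a complex tangent vector $(\xi,\xi_w)$ with $|\xi_w|\le2|\xi\phi|$. Pseudoconvexity therefore gives, with $\mathcal L$ taken in $z$,
$$\mathcal L\phi\ge-C|\xi\phi|\bigl(|\xi\phi|+|\xi\phi_v|\bigr).\tag{2}$$
This inequality is preserved by holomorphic substitutions in $z$.

**Lemma 2.1.** *Let $\gamma:(\mathbb C^k,0)\to(\mathbb C^n,0)$ be holomorphic.*

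*(a) If $\rho\circ\gamma\not\equiv0$, then $\operatorname{ord}((\rho_*-\rho)\circ\gamma)>\operatorname{ord}(\rho\circ\gamma)$. The lowest homogeneous part of $\rho\circ\gamma$ is psh and has no pure terms.*

*(b) If $\rho\circ\gamma\equiv0$, then $\sigma\circ\gamma\equiv0$. In case (B), $\gamma$ is then constant.*

*Proof.* In case (B), let $\gamma$ be nonconstant. Restricting to generic lines and using the definition of type gives
$$\operatorname{ord}(\rho_*\circ\gamma)\le T\operatorname{ord}\gamma<\operatorname{ord}((\rho_*-\rho)\circ\gamma).$$
This proves (b) in case (B), and the first claim of (a), which is trivial in case (A).

Absence of pure terms is preserved by $\gamma$. If $\rho\circ\gamma$ has order $e$, the pulled-back right side of (2) at $v=0$ is $O(|x|^{e-1})$. Comparing terms of degree $e-2$ finishes (a).

For (b) in case (A), we may assume $k=1$. Put $h=\sigma\circ\gamma$, so that $\phi(\gamma,v)=vh+O(v^2)$. Dividing (2) by $|v|$ and letting $v\to0^\pm$ gives $|h_{\tau\bar\tau}|\le C|h_\tau|^2$. Suppose $h$ has finite order $e$. Since $h$ has no pure terms, the left side has order exactly $e-2$. The right side has order at least $2e-2$, a contradiction. ∎

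In Sections 3 and 4 we assume $\rho\not\equiv0$. If $\rho\equiv0$, parts (a) and (b) of Theorem 4 hold by (1) with $F_1=w$ and $M=|w|$, and in Section 5 we take $N=0$.

## 3. Monomialization by holomorphic blow-ups

Let $(\mathcal O,\mathfrak m)$ be the ring of holomorphic germs at $0\in\mathbb C^n$. For an ideal $\mathfrak c$, let $|\mathfrak c|$ be the Euclidean norm of a fixed system of generators.

We use Hironaka's theorem [Hi] in the following form. Every nonzero ideal $\mathfrak c\subset\mathfrak m$ has a *resolution*: a projective modification $\pi:X\to B$ of a neighbourhood of $0$, with $X$ smooth, which is biholomorphic over $B\setminus V(\mathfrak c)$ and makes $\mathfrak c\mathcal O_X$ the ideal of a divisor with simple normal crossings. Given resolutions of finitely many ideals, their product has a resolution factoring through all of them.

We write $Z=\pi^{-1}(0)$. Since $\pi$ is projective and bimeromorphic, coordinates at a point of $Z$ adapted to the divisor can be chosen to be pull-backs of meromorphic germs at $0$.

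The next observation appears, for polynomials in two variables, in Bharali–Stensønes [BS].

**Lemma 3.1.** *Let $P=\sum c_{\alpha\beta}x^\alpha\bar x^\beta$ be convergent and psh. Fix $i\ne j$, and suppose all its terms satisfy $\alpha_i+\beta_i=m_i>0$ and $\alpha_j+\beta_j=m_j>0$. Then all its terms satisfy*
$$(\alpha_i-\beta_i)/m_i=(\alpha_j-\beta_j)/m_j.$$

*Proof.* By homogeneity, $P$ is defined and psh for all $(x_i,x_j)\in\mathbb C^2$. Substitute $(\tau^{m_j}x_i,\tau^{-m_i}x_j)$ for $(x_i,x_j)$. Each term is multiplied by
$$(\tau/|\tau|)^{m_j(\alpha_i-\beta_i)-m_i(\alpha_j-\beta_j)}.$$
The result is a bounded subharmonic function of $\tau\in\mathbb C^*$, hence constant. ∎

Suppose $|\rho|\lesssim|\mathfrak c|$, where $0\ne\mathfrak c\subset\mathfrak m$. Let $\pi$ resolve $\mathfrak c$, or a product having $\mathfrak c$ as a factor. In coordinates centred at $x^0\in Z$ we have $\mathfrak c\mathcal O_X=(x^m)$ with $m\neq0$. Every Taylor term of $\rho\circ\pi$ then satisfies $\alpha+\beta\ge m$, so
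$$\rho\circ\pi=P+o(|x^m|),\qquad P=\sum_{\alpha+\beta=m}c_{\alpha\beta}x^\alpha\bar x^\beta.\tag{3}$$
Call $\mathfrak c$ **sharp at $x^0$** if $P\ne0$. Equivalently, $(\rho/|\mathfrak c|)\circ\pi$ does not tend to $0$ at $x^0$.

**Lemma 3.2.** *Suppose $\mathfrak c$ is sharp at $x^0$.*

*(a) With $\theta_j=\arg x_j$, we have $P=|x^m|Q(m\cdot\theta)$, where $Q(s)=\sum c_qe^{iqs}$ is a finite sum over rational $q$, and $c_0>0$.*

*(b) There is a neighbourhood $W$ of $x^0$ such that $\rho\circ\pi$ and $x^m$ have the same order on every holomorphic curve germ centred in $W\cap Z$.*

*(c) The ideal $\mathfrak c$ is sharp at every point of $W\cap Z$, and at every point above $W\cap Z$ in a resolution factoring through $X$.*

*Proof.* By Lemma 2.1, $P$ is psh and has no pure terms. By Lemma 3.1, each of its terms has $\alpha-\beta=qm$ for some $q$, and $|q|<1$. Hence $P(\tau,\dots,\tau)$ is a nonzero subharmonic polynomial without pure terms. It is not harmonic, so its circular mean $c_0|\tau|^{|m|}$ is positive. This proves (a).

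Choose $W$ on which the error in (3) is at most $c_0|x^m|/2$. Consider a curve centred in $W\cap Z$. If $x^m$ vanishes identically on it, so does $\rho\circ\pi$. Otherwise $x^m$ has positive winding number on small circles. As such a circle is traversed repeatedly in both directions, a continuous determination of $m\cdot\theta$ takes every real value. Since $\max Q\ge c_0$, each small circle contains a point where $\rho\circ\pi\ge c_0|x^m|/2$. This proves (b).

For (c), apply (b) to the image in $X$ of a curve through the given point that is not contained in the divisor. ∎

Let $\mathfrak U$ be the set of ultrafilters on $\mathbb C^n$ that converge to $0$ and contain $\{f\ne0\}$ for every nonzero $f\in\mathcal O$. It is a closed subset of the space of all ultrafilters, so it is compact.

For a resolution $\pi$, the *centre* of $\mathcal U\in\mathfrak U$ is $\lim_{\mathcal U}\pi^{-1}\in Z$. The centre map is continuous and compatible with maps between resolutions. It is also surjective. Indeed, for $x^0\in Z$, the sets $\pi(W)\cap\{f\ne0\}$, with $W$ a neighbourhood of $x^0$ and $0\neq f\in\mathcal O$, have the finite intersection property.

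**Lemma 3.3.** *For each $\mathcal U\in\mathfrak U$ there is a nonzero ideal $\mathfrak c\subset\mathfrak m$ with $|\rho|\lesssim|\mathfrak c|$ that is sharp at the centre of $\mathcal U$ on any resolution of $\mathfrak c$.*

*Proof.* The meromorphic germs with finite $\mathcal U$-limit form a valuation ring with residue field $\mathbb C$. Let $\nu$ be its valuation. It is nonnegative on $\mathcal O$ and positive on $\mathfrak m$. For $0\ne e\in\mathcal O$ put
$$I(e)=\{g\in\mathcal O:\nu(g)\ge\nu(e)\},\qquad I^+(e)=\{g\in\mathcal O:\nu(g)>\nu(e)\}.$$
Then $I(e)=\mathbb Ce\oplus I^+(e)$ and $\mathfrak mI(e)\subset I^+(e)$.

Write $\rho(z)=R(z,\bar z)$, with $R(z,y)$ in the ring $\mathcal O_{2n}$ of holomorphic germs in $2n$ variables. For a germ $f(y)$ set $f^*(z)=\overline{f(\bar z)}$ and $\nu(f)=\nu(f^*)$. This defines ideals $J(f)$ and $J^+(f)$ in the $y$-variables in the same way.

A *functional* will mean a finite linear combination of derivatives at $0$. Let $J^\perp$ denote the functionals annihilating an ideal $J$. By Krull's intersection theorem, $J$ is their common kernel. For a functional $\lambda$ in $y$, put $R_\lambda(z)=\lambda(R(z,\cdot))$.

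*Step 1: two chains of ideals.* Start with $J_0=0$. Given $J_{j-1}$, stop if $R_\lambda=0$ for all $\lambda\in J_{j-1}^\perp$. Otherwise choose $e_j$ of least value among these $R_\lambda$. It exists because the ideal they generate is finitely generated.

Put $I_j=I(e_j)$ and $I_j^+=I^+(e_j)$. Choose a functional $\chi_j\in(I_j^+)^\perp$ in $z$ with $\chi_j(e_j)=1$. Define
$$f_j(y)=\chi_j(R(\cdot,y)),\qquad J_j=J(f_j),\qquad J_j^+=J^+(f_j).$$
We have $\lambda(f_j)=\chi_j(R_\lambda)$ for every $\lambda$. Taking $\lambda\in J_{j-1}^\perp$ with $R_\lambda=e_j$ shows that $f_j\notin J_{j-1}$. Hence $J_{j-1}\subset J_j^+\subsetneq J_j$.

If $\lambda\in J_j^\perp$, then $R_\lambda\in I_j$ and $\chi_j(R_\lambda)=0$, so $R_\lambda\in I_j^+$. Hence $I_{j+1}\subset I_j^+$. Since the $J_j$ increase strictly, the process stops, say after $h\ge1$ steps.

*Step 2: decomposition of $R$.* Fix an integer $L\geq1$. Choose a basis of $\mathcal O_y/\mathfrak m_y^L$ adapted to the images of $J_1\subset\dots\subset J_h$, and expand $R$ in it.

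A basis vector introduced at level $j$ has its dual functional in $J_{j-1}^\perp$, so its coefficient lies in $I_j$. The basis vectors beyond level $h$ have coefficient zero. Thus $R\in\sum I_jJ_j\mathcal O_{2n}+\mathfrak m_y^L\mathcal O_{2n}$ for every $L$. Krull's theorem gives $R\in\sum I_jJ_j\mathcal O_{2n}$. Consequently
$$R=\sum_{j=1}^h\bigl(t_je_j(z)f_j(y)+R_j\bigr),\qquad t_j\in\mathbb C,\quad R_j\in(I_j^+J_j+I_jJ_j^+)\mathcal O_{2n}.\tag{4}$$

Choose $\lambda_j\in(J_j^+)^\perp$ with $\lambda_j(f_j)=1$. By the inclusions of Step 1, $\chi_j\otimes\lambda_j$ annihilates every term of (4) except $t_je_jf_j$. Its value on $R$ is $1$. So $t_j=1$.

*Step 3: sharpness.* Put $\mathfrak c=\sum I_jJ_j^*$. By (4), $|\rho|\lesssim|\mathfrak c|$. Since $R(0,y)=0$, every $e_j$ lies in $\mathfrak m$, and so $\mathfrak c\subset\mathfrak m$.

On a resolution, let $\mathfrak c\mathcal O_X=(x^m)$ at the centre of $\mathcal U$. For $g\in\mathfrak c$, the holomorphic germ $(g\circ\pi)/x^m$ is a unit exactly when $\nu(g)$ is the least value on $\mathfrak c$, namely $\min_j\nu(e_jf_j^*)$.

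Put $y=\bar z$ in (4) and pull back. All the $R_j$, and all products $e_jf_j$ of nonminimal value, contribute $o(|x^m|)$. For each remaining $j$, the germ $(e_jf_j^*)\circ\pi$ is $x^m$ times a unit. So $e_j\circ\pi$ and $f_j^*\circ\pi$ are units times monomials $x^{\alpha^j}$ and $x^{m-\alpha^j}$.

The $\alpha^j$ are distinct because the $\nu(e_j)$ are distinct. Hence $P$ in (3) is a nonempty sum of distinct monomials $x^{\alpha^j}\bar x^{m-\alpha^j}$ with nonzero coefficients. ∎

**Proposition 3.4.** *There are nonzero ideals $\mathfrak c_1,\dots,\mathfrak c_s\subset\mathfrak m$ with $|\rho|\lesssim|\mathfrak c_j|$, and a resolution $\pi$ of their product, such that at each point of $Z$ some $\mathfrak c_j$ is sharp.*

*Proof.* For each $\mathcal U$, take the ideal of Lemma 3.3 and a resolution of it. By Lemma 3.2(c), this ideal is sharp at the centres of all ultrafilters in a neighbourhood of $\mathcal U$. Finitely many such neighbourhoods cover $\mathfrak U$.

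Resolve the product of the corresponding ideals by a map factoring through their resolutions. Each point of its central fibre is the centre of an ultrafilter, so Lemma 3.2(c) gives the conclusion. ∎

Fix these data, and put
$$\mathfrak c=\prod_j\mathfrak c_j,\qquad V=V(\mathfrak c),\qquad E=\pi^{-1}(V),\qquad\mu=\min_j|\mathfrak c_j|.$$
At a point of $Z$, let $x^m$ generate a sharp ideal. Since $\rho\circ\pi$ has a term with $\alpha+\beta=m$, the monomial generating each of the other ideals divides $x^m$. After renumbering the coordinates, we therefore have
$$\mu\circ\pi\asymp|x^m|,\qquad E=\{x_1\cdots x_k=0\},\qquad m=(m_1,\dots,m_k,0,\dots,0),\quad m_i>0.$$
The integer $m_i$ depends only on the component $E_i=\{x_i=0\}$ of $E$.

The function $(\rho_*-\rho)\circ\pi$ vanishes to order greater than $m_i$ along $E_i$. This is trivial in case (A). In case (B), Lemma 2.1(b) gives $V=\{0\}$, so Lemma 2.1(a) applies to $\pi$ at every point of $E$.

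A smooth function vanishing to order at least $k_i$ along $\{x_i=0\}$ for each $i$ is $O(\prod|x_i|^{k_i})$, by Taylor's formula in one variable at a time. Thus $|\rho_*|\lesssim\mu$, and the maps
$$F_j=(w,\text{ generators of }\mathfrak c_j)$$
are majorants.

*Proof of Theorem 4(a).* Write $\gamma=(\gamma',\gamma_w)$. We have
$$\operatorname{ord}(\rho\circ\gamma')=\max_j\operatorname{ord}(\mathfrak c_j\circ\gamma').$$
If $\gamma'$ lies in $V$, both sides are infinite. Otherwise, lift $\gamma'$ to $X$ and use Lemma 3.2(b).

The pure terms of $\operatorname{Re}\gamma_w$ cannot cancel terms of $\rho\circ\gamma'$. So (1) and Lemma 2.1 give
$$\operatorname{ord}(r\circ\gamma)=\min\{\operatorname{ord}\gamma_w,\operatorname{ord}(\rho\circ\gamma')\}=\max_j\operatorname{ord}(F_j\circ\gamma).\qquad∎$$

## 4. A plurisubharmonic gauge

**Proposition 4.1.** *After shrinking $B$, there are smooth functions $N>0$ and $\rho_q$ on $B\setminus V$, indexed by a finite symmetric subset of $\mathbb Q\cap[-1,1]$ containing $0$ and $\pm1$, with the following properties. The function $u=\log N$ is psh, and*
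$$N\asymp\mu,\qquad\rho_*=\sum_q\rho_q,\qquad\rho_{-q}=\overline{\rho_q},\qquad|\rho_q|\lesssim N,\qquad\lim_{z\to0}\rho_0/N=1.$$
*For every vector $\xi$, putting $a=\xi u$ and $\kappa=\mathcal Lu$, we have uniformly*
$$\bar\xi\rho_q=(1-q)\bar a\rho_q+O(N\sqrt\kappa)\qquad(q\ne-1),\tag{5}$$
$$\mathcal L\rho_q=(1-q^2)|a|^2\rho_q+O\bigl(N(\kappa+|a|\sqrt\kappa)\bigr).\tag{6}$$

*Proof.* We identify $B\setminus V$ with $X\setminus E$, and work in finitely many small charts centred at points of $Z$ and covering $Z$.

In a chart, a *constant field* is a linear combination, with constant coefficients, of
$$x_1\partial_1,\dots,x_k\partial_k,\ \partial_{k+1},\dots,\partial_n.$$
Let $\|\xi\|$ be the norm of its coefficient vector. Constant fields commute with one another, with their conjugates, and with rotations of $x_1,\dots,x_k$. They do not decrease orders of vanishing along the $E_i$. Every tangent vector outside $E$ extends to a constant field $\xi$, and then $\mathcal Lf=\xi\bar\xi f$.

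*Step 1: Fourier components.* For a smooth function $f$ vanishing to order at least $m_i$ along $E_i$, put
$$\operatorname{in}_if=\lim_{t\downarrow0}t^{-m_i}f(x_1,\dots,tx_i,\dots,x_n).$$
This is intrinsically a function on the normal bundle of $E_i$. For smooth $\chi$ we have $\operatorname{in}_i(\chi f)=\chi|_{E_i}\operatorname{in}_if$.

The function $P^i=\operatorname{in}_i(\rho_*\circ\pi)=\operatorname{in}_i(\rho\circ\pi)$ is psh. To see this, pull back (2) at $v=0$, replace $x_i$ by $tx_i$, and divide by $t^{m_i}$. Both $\rho_*\circ\pi$ and $\sigma\circ\pi$ vanish on $E_i$, the latter by Lemma 2.1(b). So the right side tends to zero as $t\to0$.

It follows that $\operatorname{in}_jP^i$ is also psh. By Lemma 3.1, for each Taylor term of $\rho\circ\pi$, the number $q=(\alpha_i-\beta_i)/m_i$ is the same for all $i\le k$ with $\alpha_i+\beta_i=m_i$. Call it the frequency of the term. If there is no such $i$, assign frequency $0$.

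In the chart, for $q\neq0$, let $\rho_q$ be the sum of the terms of frequency $q$. Put $\rho_0=\rho_*\circ\pi-\sum_{q\ne0}\rho_q$. Then, for all $i$ simultaneously, $\rho_q$ vanishes to order at least $m_i$ along $E_i$, and
$$\operatorname{in}_i\rho_q=P^i_q.$$
Here $P_q^i$ is the component of $P^i$ that is multiplied by $e^{iqm_i\theta}$ when the normal fibres are rotated through the angle $\theta$.

These conditions are intrinsic and are preserved by a partition of unity. We thus obtain global functions $\rho_q$ near $Z$ satisfying them, with $\sum\rho_q=\rho_*\circ\pi$ and $\rho_{-q}=\overline{\rho_q}$. Taylor's formula gives, in each chart,
$$\rho_q-P_q^i=O(|x_i|\mu),\qquad P_q^i=O(\mu).\tag{7}$$
The same bounds hold after applying one or two unit constant fields or their conjugates. By Lemma 3.2(a), $P_0^i=(c_0+o(1))|x^m|$ at the centre of the chart. After refining the cover, we have $\rho_0\asymp P_0^i\asymp\mu$.

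Choose $\epsilon_0>0$ with $2\epsilon_0\le1/|m|$ in all charts. Then
$$\min_{i\le k}|x_i|\lesssim\mu^{2\epsilon_0}.\tag{8}$$

*Step 2: a bounded correction.* We construct a continuous function $\psi$ near $0$, smooth off $V$, such that
$$\mathcal L\psi\gtrsim\mu^{\epsilon_0}\|\xi\|^2,\qquad|\xi\psi|^2\lesssim\mathcal L\psi.\tag{9}$$

For each chart, write the functions $x_1,\dots,x_k,1+x_{k+1},\dots,1+x_n$ as quotients of coprime germs in $\mathcal O$. Coprime germs remain coprime at nearby points, and $\pi$ is biholomorphic off $E$. So every numerator or denominator $f$ pulls back to a unit times a monomial in $x_1,\dots,x_k$. We take the charts small enough that this holds throughout them. For the germs $f$ belonging to a given chart,
$$\sum_f|\xi f/f|^2\gtrsim\|\xi\|^2,\qquad|f|\gtrsim\mu^C$$
on that chart.

Put $g_f=(|f|^2+|\mathfrak c|^{2L})^\epsilon$ and $\psi=\sum g_f$, summing over the germs of all charts. Each $\log g_f$ is psh, so $\mathcal Lg_f\ge g_f|\xi\log g_f|^2$. For a large integer $L$, on the chart belonging to $f$ we have
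$$\xi\log g_f=\epsilon\bigl(\xi f/f+O(\mu\|\xi\|)\bigr).$$
Taking $2C\epsilon\le\epsilon_0$ and shrinking $B$ gives the first inequality in (9). The second holds because $\psi$ is bounded and $\log\psi$ is psh.

Define $N=\rho_0e^{\psi-\psi(0)}$. It remains to prove $\kappa\geq0$, (5) and (6).

*Step 3: estimates on the normal bundle.* Fix a point outside $E$, and choose $i$ attaining the minimum in (8). Write $P=P^i$ and $P_q=P^i_q$.

The Levi form of $P$ is nonnegative. Its rotational Fourier components are the Levi forms of the $P_q$. So Cauchy–Schwarz gives, for constant fields $\xi_1,\xi_2$,
$$|\xi_1\bar\xi_2P_q|\le(\xi_1\bar\xi_1P_0)^{1/2}(\xi_2\bar\xi_2P_0)^{1/2}.\tag{10}$$
The constant field $\mathbf e=(2/m_i)x_i\partial_i$ satisfies
$$\mathbf eP_q=(1+q)P_q,\qquad\bar{\mathbf e}P_q=(1-q)P_q.$$

Let $a_0$ and $\kappa_0$ be the values of $\xi\log P_0$ and $\xi\bar\xi\log P_0$ at our point. Put $\xi'=\xi-a_0\mathbf e$, so that $\xi'P_0=0$ there. Since $\mathbf e\log P_0\equiv1$,
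$$\kappa_0=\xi'\bar\xi'\log P_0=\frac{\xi'\bar\xi'P_0}{P_0}\ge0.$$
By (10),
$$|\xi'\bar\xi'P_q|\le\kappa_0P_0,\qquad|\mathbf e\bar\xi'P_q|\le\sqrt{\kappa_0}\,P_0,\qquad|\xi'\bar{\mathbf e}P_q|\le\sqrt{\kappa_0}\,P_0.$$
Also $\mathbf e\bar\xi'P_q=(1+q)\bar\xi'P_q$. Substituting $\xi=a_0\mathbf e+\xi'$, we obtain
$$\begin{aligned}\bar\xi P_q&=(1-q)\bar a_0P_q+O(P_0\sqrt{\kappa_0})\qquad(q\ne-1),\\ \xi\bar\xi P_q&=(1-q^2)|a_0|^2P_q+O\bigl(P_0(\kappa_0+|a_0|\sqrt{\kappa_0})\bigr).\end{aligned}\tag{11}$$

*Step 4: absorbing the errors.* By (7)–(9), for small $B$,
$$\kappa=\kappa_0+\mathcal L\psi+O(\mu^{2\epsilon_0}\|\xi\|^2)\ge\kappa_0+\tfrac12\mathcal L\psi\ge0,$$
$$a=a_0+\xi\psi+O(\mu^{2\epsilon_0}\|\xi\|)=a_0+O(\sqrt\kappa).$$
Moreover $|a_0|\lesssim\|\xi\|$. Replacing $P_q$ by $\rho_q$ in the two lines of (11) therefore produces the respective errors
$$O(\mu^{1+2\epsilon_0}\|\xi\|)=O(N\sqrt\kappa),\qquad O(\mu^{1+2\epsilon_0}\|\xi\|^2)=O(N\kappa).$$
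Replacing $a_0$ by $a$ then gives (5) and (6). ∎

Extend $N$ by zero on $V$. It is continuous, and $\log N$ is psh by the removable singularity theorem. Thus
$$M(z,w)=\max\{|w|,N(z)\}$$
proves Theorem 4(b).

## 5. The barrier: proof of Theorem 4(c)

Choose $R\geq1$ with $|\rho_*|\le RN/8$. For a small neighbourhood $U$ of $0$, put
$$\Omega_1=\Omega\cap U\cap\{|w|<200RN\},\qquad\Omega_2=\Omega\cap U\cap\{|w|>RN/2\}.$$
These sets cover $\Omega\cap U$, because $r=0$ where $w=N=0$. We construct a psh function on each and glue them.

**On $\Omega_1$.** Define the bounded functions
$$h=\frac{w+2\rho_1}N,\qquad h_q=\frac{\rho_q}N\quad(0<|q|<1).$$
Sums over $q$ in this section are over $0<|q|<1$. By (1), the inequality $r<0$, and $\rho_0/N\to1$, we have for small $U$
$$S:=\operatorname{Re}h+\sum h_q=\frac{\operatorname{Re}w+\rho_*-\rho_0}N\le-\frac12.\tag{12}$$

For $\xi\in\mathbb C^{n+1}$ put
$$a=\xi u,\qquad\kappa=\mathcal Lu,\qquad b=\xi h-ah,\qquad\mathcal E=\kappa+|a|\sqrt\kappa.$$
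For any function $f$,
$$N^{-1}\mathcal L(Nf)=\mathcal Lf+a\bar\xi f+\bar a\xi f+(|a|^2+\kappa)f.$$
Using (5), its conjugate, and (6), we find
$$\xi h_q=qah_q+O(\sqrt\kappa),\qquad\bar\xi h_q=-q\bar ah_q+O(\sqrt\kappa),\qquad\mathcal Lh_q=-q^2|a|^2h_q+O(\mathcal E).$$
Since $w$ is holomorphic, the case $q=1$ of (5) and (6) gives
$$\bar\xi h=-\bar ah+O(\sqrt\kappa),\qquad\mathcal Lh=-|a|^2h-\bar ab+O(\mathcal E).$$
In particular,
$$\mathcal L|h|^2=|\xi h|^2+|\bar\xi h|^2+2\operatorname{Re}(\bar h\mathcal Lh)=|b|^2+O(\mathcal E).$$

Now consider the bounded real function
$$H=\operatorname{Re}h+\sum q^{-2}h_q+2|h|^2.$$
By (12) and the arithmetic-geometric mean inequality,
$$\mathcal LH=-S|a|^2-\operatorname{Re}(\bar ab)+2|b|^2+O(\mathcal E)\ge\tfrac18|a|^2+|b|^2-C\kappa.$$
Also $|\xi H|^2\lesssim|a|^2+|b|^2+\kappa$.

Choose $\epsilon>0$ with $\epsilon C\le1/2$ and $|\epsilon H|\le1/2$. Then $\Phi_1=u+\epsilon H$ satisfies
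$$\mathcal L\Phi_1\gtrsim|a|^2+|b|^2+\kappa\gtrsim|\xi\Phi_1|^2.$$
As in the Diederich–Fornæss construction, it follows that $\Psi_1=-e^{-\eta\Phi_1}$ is psh for all small $\eta>0$.

**On $\Omega_2$.** For small $U$, (1) gives $\operatorname{Re}w<|w|/2$. So the principal branch defines a pluriharmonic function
$$\Psi_2=-\operatorname{Re}\Big(\frac{-w}{10R}\Big)^{-\eta}=:-e^{-\eta\Phi_2}.$$
For small $\eta$,
$$0\le\Phi_2-\log\frac{|w|}{10R}\le-\frac1\eta\log\cos(\pi\eta)\le\frac12.$$

**Gluing.** We have $\Psi_1>\Psi_2$ where $|w|=RN$, and $\Psi_2>\Psi_1$ where $|w|=100RN$. Define $\Psi$ to be $\Psi_1$ for $|w|\le RN$, to be $\Psi_2$ for $|w|\ge100RN$, and to be $\max(\Psi_1,\Psi_2)$ in between. Then $\Psi$ is continuous and psh, and $-\Psi\asymp M^{-\eta}$. ∎

## 6. The Bergman kernel

### Integrals over sublevel sets

This subsection adapts the Reinhardt chart argument of [CL, Lemmas 2 and 3].

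Let $F\not\equiv0$ be a holomorphic map germ on $(\mathbb C^d,0)$ with $F(0)=0$. Let $\Pi$ resolve its ideal. At $x^0\in\Pi^{-1}(0)$, choose coordinates with $|F\circ\Pi|\asymp|x^m|$ and $|\det\Pi'|\asymp|x^e|$.

For a multi-index $\alpha$, let $\lambda_{x^0,\alpha}(f)$ be the coefficient of $x^\alpha$ in $f\circ\Pi$. Put
$$\omega_{x^0,\alpha}(t)=t^{2c}|\log t|^{l-1},\qquad c=\min_{m_i>0}\frac{\alpha_i+e_i+1}{m_i},$$
where $l$ is the number of indices attaining the minimum. In polar coordinates one sees that the integral of $|x^{\alpha+e}|^2$ over the part of a small polydisc where $|x^m|<t$ is comparable to $\omega_{x^0,\alpha}(t)$.

**Lemma 6.1.** *(a) Fix a neighbourhood $U_0$ of $0$. Uniformly for small $t$ and for $f$ holomorphic on $U_0\cap\{|F|<t\}$,*
$$|\lambda_{x^0,\alpha}(f)|^2\,\omega_{x^0,\alpha}(t)\lesssim\int_{U_0\cap\{|F|<t\}}|f|^2.$$

*(b) For a fixed germ $f\neq0$ and small $U_0$, this integral is $O(\omega(t))$, where $\omega$ is the asymptotically largest $\omega_{x^0,\alpha}$ with $\lambda_{x^0,\alpha}(f)\ne0$.*

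*Proof.* The part of a polydisc where $|x^m|<t$ is a complete Reinhardt domain. On it, monomials are orthogonal for the weight $|x^e|^2$. This gives (a).

Near each $x^0$, the function $|f\circ\Pi|$ is bounded by a constant times a finite sum of moduli of monomials occurring in it. Compactness of $\Pi^{-1}(0)$ gives (b). ∎

Taking $f=1$ gives $v_F\asymp\max_{x^0}\omega_{x^0,0}$, which is the volume formula of the introduction. Since $\lambda_{x^0,0}(f)=f(0)$, we also get
$$|f(0)|^2v_F(t)\lesssim\int_{U_0\cap\{|F|<t\}}|f|^2.\tag{13}$$

### Extension from sublevel sets

The following lemma is known; compare [CL, Proposition 1]. We write $A^2$ for the Bergman space.

**Lemma 6.2.** *Let $D\subset\mathbb C^d$ be bounded and pseudoconvex, and let $A>0$. Let $g<0$ be psh on $D$, with $g(y)\le\log|y-\zeta|+O(1)$ near $\zeta\in D$. Every $f\in A^2(\{g<-A\})$ has the same $1$-jet at $\zeta$ as some $\tilde f\in A^2(D)$ with $\|\tilde f\|\le C(A,d)\|f\|$.*

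*Proof.* Put $\psi=-\log(-g)$, so that $i\partial\psi\wedge\bar\partial\psi\le i\partial\bar\partial\psi$. For psh $\varphi$ and a $\bar\partial$-closed $(0,1)$-form $\beta$, the Donnelly–Fefferman estimate (see [Bł]) solves $\bar\partial v=\beta$ with
$$\int|v|^2e^{-\varphi}\le C\int|\beta|^2_{i\partial\bar\partial\psi}e^{-\varphi},$$
where $C$ is absolute.

Take a cut-off $\chi(\psi)$ equal to $1$ on $\{g<-3A\}$ and to $0$ on $\{g>-2A\}$. Apply the estimate with $\beta=f\bar\partial\chi(\psi)$ and $\varphi=(2d+2)g$. The right side is at most $C(A,d)\|f\|^2$. The solution $v$ is holomorphic near $\zeta$ and must vanish there to order at least two. Put $\tilde f=\chi(\psi)f-v$. ∎

### Proof of Theorem 1

By the localization theorem [DFH], the Bergman kernels of $\Omega$ and $\Omega\cap U$ are comparable near $p$, and so are the Bergman metrics. We may therefore use the coordinates of Section 2. Let $U$ be a small ball about $0$ such that Theorem 4 and the volume formulas for the $F_j$ hold on $2U$.

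Fix a cone. For $\zeta$ in it, put $t=-r(\zeta)$, so that $t\asymp\delta(\zeta)\asymp|\zeta|$. All constants below are independent of $\zeta$. Taylor's formula gives
$$r(y)=r(y-\zeta)-t+O(|y-\zeta|\,|\zeta|).$$
Hence, if $U$ is small enough,
$$\{y\in U:|r(y-\zeta)|<t/2\}\subset\Omega.\tag{14}$$

*Upper bound.* Let $G$ be any majorant. By (14), the set $\Omega\cap U$ contains $\zeta+(U_0\cap\{|G|<\theta t\})$ for some small $U_0$ and $\theta>0$. By (13),
$$K_{\Omega\cap U}(\zeta)\lesssim1/v_G(t).\tag{15}$$

*Lower bound.* Put $\varphi(y)=\log(M(y-\zeta)/t)$, which is psh. The function $\min_j|F_j|\asymp M$ is Lipschitz, and $|\zeta|\lesssim t$. So there is $L_0>0$ such that $M(y)\asymp M(y-\zeta)$ wherever $\varphi(y)\ge L_0$. On that part of $\Omega\cap U$, Theorem 4(c) gives
$$-C_1e^{-\eta\varphi}\le t^\eta\Psi\le-c_1e^{-\eta\varphi}.$$

Choose $L>L_0$ with $C_1e^{-\eta L}\le\frac14c_1e^{-\eta L_0}$, and define $\Lambda$ by $\Lambda c_1e^{-\eta L_0}=2L$. On $\Omega\cap U$ set
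$$g=\begin{cases}\varphi-2L,&\varphi\le L_0,\\ \max\{\varphi-2L,\ \Lambda t^\eta\Psi\},&L_0\le\varphi\le L,\\ \Lambda t^\eta\Psi,&\varphi\ge L.\end{cases}$$
Where $\varphi=L_0$, we have $\Lambda t^\eta\Psi\le-2L<\varphi-2L$. Where $\varphi=L$, we have $\Lambda t^\eta\Psi\ge-L/2>\varphi-2L$. So $g$ is a negative psh function. It satisfies $g\ge-2L$ on $\{\varphi\ge L_0\}$. It has the pole required by Lemma 6.2, since $M(y)\lesssim|y|$.

Fix a small $\theta\in(0,1)$. By (14) and $|r|\lesssim M$,
$$P_\zeta:=\{y\in U:M(y-\zeta)<\theta t\}=\{g<\log\theta-2L\}\subset\Omega\cap U.\tag{16}$$
Applying Lemma 6.2 to the constant function $1$ on $P_\zeta$ yields
$$K_{\Omega\cap U}(\zeta)\gtrsim\frac1{\operatorname{Vol}P_\zeta}\gtrsim\frac1{\sum_jv_{F_j}(t)}.$$

Let $F$ be an $F_j$ whose volume function is asymptotically largest. Together with (15), this gives $K_{\Omega\cap U}(\zeta)\asymp1/v_F(t)$, and also $v_G\lesssim v_F$ for every majorant $G$. In particular, $c_p(F)$ is minimal.

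Finally, $v_{F_j}(t)\asymp t^2\operatorname{Vol}_{\mathbb C^n}\{|\mathfrak c_j|<t\}$, so $l\le n=d-1$. If $\rho\equiv0$, then $F=w$ and $l=1$. ∎

## 7. The exponent: proof of Theorem 2

In this section and the next, $\mathfrak m$ is the maximal ideal at $p\in\mathbb C^d$.

For a nonzero ideal $\mathfrak a\subset\mathfrak m$, define $C_k(\mathfrak a)$ like $C_k(p)$, with $|\mathfrak a|$ in place of $r$. Put $\beta_k(\mathfrak a)=d-\frac1k\dim C_k(\mathfrak a)$. We use three known results.

* If $\mathfrak b$ contains a power of $\mathfrak m$, then $c_p(\mathfrak b)\le\beta_k(\mathfrak b)$. Equality holds when $k$ is divisible by all multiplicities of $\mathfrak b$ on a resolution (Mustață [Mu, §3]).
* One has $c_p(\mathfrak a+\mathfrak b)\le c_p(\mathfrak a)+c_p(\mathfrak b)$ (Demailly–Kollár [DK]).
* The exponents of algebraic ideals on smooth $d$-dimensional varieties satisfy the ascending chain condition (de Fernex–Ein–Mustață [dFEM]).

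For fixed $h$, the ideals between $\mathfrak m^h$ and $\mathfrak m$ form an algebraic family of finite type. By resolution, generic smoothness and Noetherian induction on the base, they have resolutions with uniformly bounded multiplicities. So a single integer $k(h)\geq2$, depending only on $h$ and $d$, gives equality in Mustață's theorem for all of them. Consequently, for every $\mathfrak a$,
$$c_p(\mathfrak a)\le c_p(\mathfrak a+\mathfrak m^k)\le\beta_k(\mathfrak a+\mathfrak m^k)=\beta_k(\mathfrak a),$$
$$\beta_{k(h)}(\mathfrak a)\le\beta_{k(h)}(\mathfrak a+\mathfrak m^h)=c_p(\mathfrak a+\mathfrak m^h)\le c_p(\mathfrak a)+d/h.$$

By Theorem 4(a), $C_k(p)=\bigcup_jC_k((F_j))$, which is complex algebraic. Also $c(p)=\min_jc_p(F_j)$. Writing $\beta_k(p)=d-\frac1k\dim C_k(p)$, we obtain
$$c(p)\le\beta_k(p)\quad\text{for all }k,\qquad\beta_{k(h)}(p)\le c(p)+d/h.\tag{17}$$
This proves part 1.

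The same inequalities show that each $c(p)$ is a limit of exponents of the algebraic ideals $(F)+\mathfrak m^h$. The ascending chain condition passes from a subset of $\mathbb R$ to its closure. This proves part 3.

For part 2, note that boundary points near $p$ are admissible, since finite type is an open condition [DA]. We adapt the semicontinuity argument of [Mu].

The sets $C_k(p')$ are invariant under the action $v_j\mapsto\tau^jv_j$. Let $e=\dim C_k(p)$. Graded Noether normalization gives $e$ weighted homogeneous polynomials whose only common zero on $C_k(p)$ is the origin.

The condition $v\in C_k(p')$ is closed in $(p',v)$, and every nonzero orbit meets the unit sphere. By compactness, these polynomials have the same property on $C_k(p')$ for $p'$ near $p$. Every component of $C_k(p')$ contains the origin, so $\dim C_k(p')\le e$.

Taking $k=k(h)$ and using (17), we get $c(p')\ge c(p)-d/h$ for $p'$ near $p$. By part 3, for large $h$ no exponent lies in $[c(p)-d/h,\,c(p))$. Hence $c(p')\ge c(p)$. ∎

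## 8. The Bergman metric: proof of Theorem 3

Use the coordinates and notation of Section 6. Recall that $B_D(\zeta;Y)^2=S_D(\zeta;Y)/K_D(\zeta)$, where
$$S_D(\zeta;Y)=\sup\{|Yf(\zeta)|^2:f\in A^2(D),\ f(\zeta)=0,\ \|f\|\le1\}.$$
By (16) and Lemma 6.2, $S_{\Omega\cap U}(\zeta;Y)\asymp S_{P_\zeta}(\zeta;Y)$.

In case (B) we have $V=\{0\}$, so $|y|^C\lesssim M(y)\lesssim|y|$. Thus, for small $t$, we have $P_\zeta=\zeta+D_t$ with $D_t=\{M<\theta t\}$. The set $D_t$ lies between balls about $0$ of radii comparable to $t$ and $t^{1/C}$. Let $\|\cdot\|_t$ be the $L^2$ norm on $D_t$.

Apply Lemma 6.1 to all the $F_j$. The exponents of the resulting functions $\omega_{x^0,\alpha}$ have bounded denominators. So we can list these functions as $\omega_1,\omega_2,\dots$, with $\omega_{k+1}=o(\omega_k)$ and with exponents tending to infinity.

Let $\Lambda_k$ be the span of the restrictions to $\mathfrak m$ of those $\lambda_{x^0,\alpha}$ whose associated function is among $\omega_1,\dots,\omega_k$. Put $\Lambda_0=0$. Since $M\asymp\min_j|F_j|$, Lemma 6.1 gives two facts.

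* **(i)** For fixed $\lambda\in\Lambda_k$, we have $|\lambda(f)|^2\omega_k(t)\lesssim\|f\|_t^2$ for all $f\in A^2(D_t)$ with $f(0)=0$.
* **(ii)** If a fixed germ $f\in\mathfrak m$ is annihilated by $\Lambda_{k-1}$, then $\|f\|_t^2\lesssim\omega_k(t)$.

A germ in $\mathfrak m^h$ has $\|f\|_t^2=O(t^{2h/C})$. So (i) shows that $\Lambda_k$ annihilates some power of $\mathfrak m$.

Regard vectors $Y\in\mathbb C^d$ as functionals $f\mapsto Yf(0)$, and put $T_k=\Lambda_k\cap\mathbb C^d$. Let $\ell\neq0$ be a linear form vanishing on $T_{k-1}$. By duality in $\mathfrak m/\mathfrak m^h$ for large $h$, there is a polynomial $f\in\mathfrak m$, annihilated by $\Lambda_{k-1}$, with $df(0)=\ell$. By (ii) and the inner ball,
$$t^{2d+2}\lesssim\|f\|_t^2\lesssim\omega_k(t).\tag{18}$$
In particular, $T_k=\mathbb C^d$ for large $k$.

Choose a basis $Y_1,\dots,Y_d$ adapted to the flag $(T_k)$, with dual basis $\ell_1,\dots,\ell_d$. Let $k_j$ be the least index with $Y_j\in T_{k_j}$. Then $\ell_j$ vanishes on $T_{k_j-1}$. Applying (i) to each $Y_j$, and (18) to each $\ell_j$, gives
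$$S_{D_t}(0;Y)\asymp\sum_j\frac{|\ell_j(Y)|^2}{\omega_{k_j}(t)}.$$
Dividing by the kernel estimate of Theorem 1 proves Theorem 3 in our coordinates.

It remains to return to the original coordinates. Let $\Theta$ be the coordinate change. We have shown that $B_\Omega(\zeta;Y)\asymp|\Theta'(\zeta)Y|_\delta$, for a norm $|\cdot|_\delta$ of the stated form.

In a cone,
$$|Y|\lesssim B_\Omega(\zeta;Y)\lesssim|Y|/\delta.$$
The first inequality holds because $\Omega$ is bounded. The second follows from Cauchy's estimate, since Theorem 1, applied in a wider cone, gives $K_\Omega\asymp K_\Omega(\zeta)$ on the ball of radius $\delta/2$ about $\zeta$.

Hence $|Y|\lesssim|Y|_\delta\lesssim|Y|/\delta$. As $\Theta'(\zeta)-\Theta'(p)=O(\delta)$, the quantities $|\Theta'(\zeta)Y|_\delta$ and $|\Theta'(p)Y|_\delta$ differ by $O(|Y|)$. Both are bounded below by a multiple of $|Y|$, so they are comparable. Theorem 3 follows with the forms $\ell_j\circ\Theta'(p)$. ∎
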